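\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{definition}{Definition}[section]
\numberwithin{equation}{section}
\newcommand{\R}{{\mathbb R}}
\newcommand{\loc}{{\rm loc}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\supp}{\operatorname{supp}}

\begin{document}
\title{Optimal partial regularity of minimal solutions\\
to a supercritical semilinear heat equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the minimal nonnegative solution to $\partial_tu=\Delta u+u^p$ on $\R^N$,
or on a half space with the zero Dirichlet condition, including its continuation beyond blow-up.
The initial trace is any measure strictly below the threshold for local solvability,
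for instance any bounded function. Let $p$ be Sobolev supercritical and suppose that
$\beta:=2(p+1)/(p-1)$ is not an integer. We prove that the solution is classical outside a closed set
of parabolic Hausdorff dimension at most $\lfloor N-\beta\rfloor$.
This bound is attained, and it is smaller by more than two than the bound given by the energy method.
No symmetry is assumed. In particular, the set of singular times has dimension zero if $N=3$
and Lebesgue measure zero if $N=4$.
\end{abstract}

\noindent{\it MSC:} 35K58, 35B65, 35B44, 35A21

\noindent{\it Keywords:} semilinear heat equation, minimal solution, initial trace,
continuation beyond blow-up, partial regularity

\section{Introduction}
Let $N\ge3$, $p>1$, and $T\in(0,\infty]$. Let $\Omega$ be either the half space
$\R^{N-1}\times(0,\infty)$, with $\omega(x):=x_N$, or $\R^N$, with $\omega(x):=1$.
The subject of this paper is the regularity of the minimal nonnegative solution to
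\begin{equation}
\tag{P}\label{P}
\left\{
\begin{array}{ll}
\partial_tu=\Delta u+u^p,\quad & x\in\Omega,\ t\in(0,T),\\
u=0, & x\in\partial\Omega,\ t\in(0,T),\\
\omega(x)u(x,0)=\mu, & x\in\overline\Omega,
\end{array}
\right.
\end{equation}
where $\mu$ is a nonnegative Radon measure on $\overline\Omega$.
Hisa, Ishige, and Takahashi \cite{HIT} showed that every nonnegative solution on the half space
has an initial trace of this kind, and they found the strongest singularities that a trace can have.
The solutions of their theory are only measurable and finite almost everywhere.
When $p>p_S:=(N+2)/(N-2)$, this generality is needed even for smooth data,
because the minimal solution may blow up and yet continue to exist.
One would therefore like to know how far such a solution can be from a classical one.
To our knowledge it was not known, even for $N=3$, whether a nonradial minimal solution
can remain singular throughout a time interval after it blows up.

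Set
\[
\beta:=\frac{2(p+1)}{p-1},\qquad d:=\lfloor N-\beta\rfloor .
\]
Throughout the paper we assume that $\beta<N$ and that $\beta$ is not an integer, that is,
\begin{equation}
\tag{A}\label{A}
p>p_S,\qquad p\ne\frac{k+2}{k-2}\quad\mbox{for all integers $k$ with $3\le k<N$}.
\end{equation}
For $N=3$ this is the whole supercritical range. We have three objectives:
\begin{itemize}
\item[(O1)] to prove that the singular set of the minimal solution avoids $\partial\Omega$
and has parabolic dimension at most $d$;
\item[(O2)] to show that the value $d$ is attained, and that the bound fails for solutions which are not minimal;
\item[(O3)] to show that the Joseph--Lundgren exponent is the threshold for the existence of minimal solutions
of locally finite energy with a persistent point singularity.
\end{itemize}

The solvability of problem~\eqref{P} has been studied extensively
(see e.g.\ \cite{BP,DP,HI18,HI24,HIT,Ng}), and so has continuation beyond blow-up
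(see e.g.\ \cite{BC,CDZ,FMP,GV,MM,NST,QS}). We first recall the results closest to ours.

\subsection{Solvability and continuation beyond blow-up}
\begin{itemize}
\item[(F1)] If problem~\eqref{P} has a solution in $\Omega\times(0,T)$, then the solution $h_\mu$
of the linear problem with the same data satisfies $\|h_\mu(t)\|_\infty\le C(N,p)t^{-1/(p-1)}$ for $0<t<T$.
See \cite[Theorem~1.2 and Lemma~2.2]{HIT} and, for $\Omega=\R^N$, \cite{HI18}.
\item[(F2)] For $p<p_S$, blow-up is complete under mild hypotheses, so there is nothing to continue \cite{BC}.
For $p>p_S$, there are minimal solutions with bounded data that blow up in finite time
and exist for all time \cite{GV,Mi,So}.
\item[(F3)] Under suitable hypotheses, a radially symmetric continuation becomes classical again
immediately after the blow-up time. This is due to Fila, Matano, and Pol\'a\v cik \cite{FMP}
and to Matano and Merle \cite{MM}. The proofs count intersections of radial solutions.
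\item[(F4)] Without symmetry, Chou, Du, and Zheng \cite{CDZ} proved that the borderline solutions of \cite{NST}
in bounded convex domains are classical outside a closed set of parabolic dimension at most
$N+2-\beta$, and are classical for large times. See also \cite{BS,So,WW}.
\end{itemize}
A time interval has parabolic dimension two, and $N+2-\beta>2$.
Thus (F4) never excludes a singularity that is present at every time of an interval.

\subsection{Notation and definition of solutions}
Put $a:=2/(p-1)$, so that $\beta=2a+2$, and put
\[
\gamma:=N+2-\beta,\qquad N_*:=\beta+4+\sqrt{16+8a}.
\]
The Joseph--Lundgren exponent is $p_{JL}:=1+4/(N-4-2\sqrt{N-1})$ if $N\ge11$, and $p_{JL}:=\infty$ otherwise.
We have $p\ge p_{JL}$ if and only if $N\ge N_*$.

We write $z=(x,t)$ for points of $\R^{N+1}$ and use the metric $\max\{|x-x'|,|t-t'|^{1/2}\}$.
Diameters, the Hausdorff measures ${\mathcal H}^s$, and the Hausdorff dimension $\dim_P$ refer to this metric. Set
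\[
P(z,r):=B(x,r)\times(t-r^2,t+r^2),\qquad P^-(z,r):=B(x,r)\times(t-r^2,t),
\]
and $P_r:=P(0,r)$, $P_r^-:=P^-(0,r)$, $Q_T:=\Omega\times(0,T)$.
The space $H^1_\loc$ involves both space and time derivatives.
A {\it classical solution} is a real-valued $C^{2,1}$ solution to
\begin{equation}
\tag{E}\label{E}
\partial_tv=\Delta v+|v|^{p-1}v .
\end{equation}
For $z_0=(x_0,t_0)$ and $r>0$, define
\[
v_{z_0,r}(x,t):=r^av(x_0+rx,t_0+r^2t),\qquad
\Lambda_{z_0}v:=av+(x-x_0)\cdot\nabla v+2(t-t_0)\partial_tv .
\]
The map $v\mapsto v_{z_0,r}$ preserves \eqref{E}. The identity $\Lambda_{z_0}v=0$ in $\{t<t_0\}$
means that $v_{z_0,r}$ is independent of $r$ in $\{t<0\}$.

Let $G(x,y,t)$ be the Dirichlet heat kernel of $\Omega$ and $G(t)$ its semigroup.
Extend $G(x,y,t)/\omega(y)$ continuously to $y\in\overline\Omega$, and let $h_\mu(x,t)$
be its integral with respect to $d\mu(y)$. A function $u_0$ is identified with the measure $\omega u_0\,dx$.
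We use the notion of solution from \cite{HIT}.

\begin{definition}
A nonnegative measurable function $u$, finite almost everywhere in $Q_T$, is a solution to problem~\eqref{P} in $Q_T$ if
\begin{equation}\label{mild}
u(t)=h_\mu(t)+\int_0^tG(t-s)u(s)^p\,ds\quad\mbox{a.e.\ in $Q_T$}.
\end{equation}
It is a supersolution if \eqref{mild} holds with ``$\ge$''.
\end{definition}
If a supersolution exists, the Picard iterates starting from zero increase to the {\it minimal solution} $u_\mu$.
It satisfies \eqref{mild} at every point, with values in $[0,\infty]$, and it lies below every supersolution.

The {\it singular set} $S(u)$ of a function $u$ consists of the points near which $u$ is not essentially bounded.
It is relatively closed, and for $u=u_\mu$ we regard it as a subset of $\overline\Omega\times(0,T)$.
The functions in Theorems~\ref{T1} and \ref{T2} are classical solutions outside their singular sets,
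by the usual parabolic estimates.

\subsection{Main results}
Our first theorem concerns problem~\eqref{P}.

\begin{theorem}\label{T1}
Assume \eqref{A}, and let $u=u_\mu$ be the minimal solution to problem~\eqref{P} in $Q_T$.
Suppose that one of the following holds:
\begin{itemize}
\item[{\rm (a)}] for some $\kappa>1$, problem~\eqref{P} with the data $\kappa\mu$ has a local-in-time solution;
\item[{\rm (b)}] $u\in L^{p+1}_\loc(\overline\Omega\times(0,T))$.
\end{itemize}
Then:
\begin{itemize}
\item[{\rm (i)}] $S(u)$ does not meet $\partial\Omega\times(0,T)$, and $\dim_PS(u)\le d$;
\item[{\rm (ii)}] if $p<p_{JL}$, then, for every $1/2$-H\"older continuous curve $\xi$,
the set of times $t$ with $(\xi(t),t)\in S(u)$ has Hausdorff dimension zero.
\end{itemize}
\end{theorem}
Condition (a) holds for all bounded data, and for all subthreshold multiples of the optimal singularities
in \cite[Section~5.3]{HIT}. It concerns an arbitrarily short time interval,
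while the conclusion holds on all of $(0,T)$. Projecting $S(u)$ to the time axis gives the next result.

\begin{corollary}\label{C1}
In Theorem~{\rm\ref{T1}}, $u$ is classical near $\overline\Omega\times\{t\}$ for all $t\in(0,T)$
outside a set of Hausdorff dimension at most $d/2$. This set has
\begin{itemize}
\item[{\rm (i)}] dimension zero if $N=3$ or $p<(N+1)/(N-3)$;
\item[{\rm (ii)}] Lebesgue measure zero if $N\le4$ or $p<N/(N-4)$.
\end{itemize}
\end{corollary}

Theorem~\ref{T1} rests on a purely local statement. It also applies in the interior of other domains,
for example to the borderline solutions in (F4).

\begin{theorem}\label{T2}
Assume \eqref{A}. Let $D\subset\R^{N+1}$ be open, and let $0\le u_1\le u_2\le\cdots$ be classical solutions in $D$
whose limit $u$ belongs to $L^{p+1}_\loc(D)$. Then $\dim_PS(u)\le d$.
If $p<p_{JL}$, then the intersection of $S(u)$ with the graph $\{(\xi(t),t)\}$ of any $1/2$-H\"older continuous curve
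has dimension zero.
\end{theorem}

These results are sharp in the following sense.

\begin{theorem}\label{T3}
Assume \eqref{A} and let $\Omega=\R^N$.
\begin{itemize}
\item[{\rm (i)}] There are bounded data whose minimal solution $u$ is global and satisfies $\dim_PS(u)=d$.
\item[{\rm (ii)}] There is a solution $u$ to problem~\eqref{P} which is a limit in $L^{p+1}_\loc$
of nonnegative classical solutions and satisfies $\dim_PS(u)=d+2$.
\item[{\rm (iii)}] If $p\ge p_{JL}$, there is a minimal solution $u\in L^{p+1}_\loc(Q_\infty)$
with $S(u)=\{0\}\times(0,\infty)$.
\end{itemize}
\end{theorem}

\begin{remark}
{\rm At the finitely many exponents $p\ge p_S$ excluded by \eqref{A}, energy can concentrate without
leaving any trace in $L^1$, and our proof does not apply.
We also do not claim that singular times are isolated, as they are in (F3) for radial solutions.}
\end{remark}

Let us describe the proof of Theorem~\ref{T2}. By Theorem~\ref{T3}~(ii), no argument that applies to
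all limits of classical solutions can give a bound better than $d+2$, so the ordering of the $u_n$ has to be used.
Fix a singular point and measure the gap $u-u_n$, after rescaling, slightly later in time.
The gap is of unit size at very small scales, because $u_n$ is smooth, and at any fixed scale it tends to zero as $n\to\infty$.
Being a supersolution to the heat equation, it loses at most a bounded factor from one scale to the next larger one.
Hence, at most scales, it also {\it gains} at most a bounded factor.
At such a scale a time-independent blow-up limit must be stable, and stable cones need more than $\beta+8$ variables.
This removes the two dimensions contributed by the time direction.

Several tools come from earlier work. The monotonicity formula is that of Giga and Kohn \cite{GK},
and Lemma~\ref{L21} is a form of the estimates in \cite{CDZ,BS}.
Lemma~\ref{L22} is the compactness theorem for nonintegral $\beta$ of Wang and Wei \cite{WW},
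which builds on Lin's analysis of defect measures \cite{Lin}.
Lemma~\ref{L24} is the familiar computation for stable solutions (cf.\ \cite{Fa}).
We include proofs of these three lemmas.
The logarithmic test function in Lemma~\ref{L31} comes from the theory of singular potentials \cite{BG,CM},
and the covering scheme follows Cheeger and Naber \cite{CN}.
The instability of the singular steady state was used to prove regularization for radial solutions in \cite{GV,SW}.
Growth estimates for one-sided perturbations play a related role for minimal hypersurfaces \cite{HS,CMS}.

Section~2 contains the energy estimates and the lemma on stable cones.
Theorems~\ref{T2}, \ref{T1}, and \ref{T3} are proved in Sections~3, 4, and 5, respectively.

\section{Preliminaries}
The letters $C$ and $c$ stand for positive constants that may change from line to line.
Solutions in this section may change sign, except in Lemma~\ref{L24}.
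With $e:=\frac12|\nabla v|^2-\frac1{p+1}|v|^{p+1}$, a classical solution satisfies
\begin{equation}\label{ids}
\begin{gathered}
(\partial_t-\Delta)\frac{v^2}2=|v|^{p+1}-|\nabla v|^2,\qquad
\partial_te=\dv(v_t\nabla v)-v_t^2,\\
\nabla e-\dv(\nabla v\otimes\nabla v)=-v_t\nabla v .
\end{gathered}
\end{equation}
Testing the first two identities with cutoff functions shows that a bound in $L^{p+1}_\loc$ implies a bound in $H^1_\loc$.

\begin{lemma}\label{L21}
Let $v$ be a classical solution near $\overline{P_4^-}$. Put $\delta:=\iint_{P_4^-}|v|^{p+1}$
and $\delta_*:=\delta+\delta^{2/(p+1)}$. There are $C,\epsilon_0>0$, depending only on $N$ and $p$, such that:
\begin{itemize}
\item[{\rm (i)}] for $z_0\in\overline{P_1^-}$, $0<r\le1$, and $L\ge4$,
\[
r^{-\gamma}\int_{t_0-4r^2}^{t_0-r^2}\int_{B(x_0,r)}|v|^{p+1}\,dx\,dt\le C(L\delta_*+L^{-a});
\]
\item[{\rm (ii)}] $\displaystyle\iint_{P_1^-}|\Lambda_0v|^2|t|^{a-\frac N2-1}e^{-|x|^2/(4|t|)}\,dx\,dt\le C\delta_*$;
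\item[{\rm (iii)}] if $\delta\le\epsilon_0$, then $|v|\le4^a$ in $P^-_{1/2}$.
\end{itemize}
\end{lemma}
{\bf Proof.}
The first identity in \eqref{ids} gives
\begin{equation}\label{cacc}
\iint_{P_3^-}(|\nabla v|^2+v^2+|v|^{p+1})\le C\delta_* .
\end{equation}
Take $\chi\in C_0^\infty(B(0,3))$ with $0\le\chi\le1$ and $\chi=1$ in $B(0,2)$.
Fix $z_0\in\overline{P_1^-}$. For $0<\tau:=t_0-t<8$, set
\[
y:=\frac{x-x_0}{\sqrt\tau},\quad s:=-\log\tau,\quad w(y,s):=\tau^{a/2}v(x,t),\quad
\rho(y):=e^{-|y|^2/4},
\]
and write $\langle f\rangle:=\int f\,\chi(x)^2\rho\,dy$. Then
\[
w_s=\rho^{-1}\dv(\rho\nabla w)-\frac a2w+|w|^{p-1}w,\qquad w_s=-\frac12\tau^{a/2}\Lambda_{z_0}v .
\]
Let $E(s):=\langle\frac12|\nabla w|^2+\frac a4w^2-\frac1{p+1}|w|^{p+1}\rangle$.
Multiplying the equation by $w_s\chi^2\rho$ and by $w\chi^2\rho$, we obtain
\begin{equation}\label{GK}
E'\le-\frac12\langle w_s^2\rangle+R,\qquad
\frac{p-1}{p+1}\langle|w|^{p+1}\rangle\le2E+\frac12\langle w^2\rangle'+R .
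\end{equation}
Here $R(s)$ is a constant times the integral of $(|\nabla w|^2+w^2+|w|^{p+1})\rho$
over the set where $2\le|x|\le3$. On this set $\rho\le e^{-1/(4\tau)}$, so \eqref{cacc} yields $\int R\,ds\le C\delta_*$.
By \eqref{cacc} we also find $s_0\in(-\log8,-\log4)$ with $E(s_0)\le C\delta_*$.
Hence $E(s)\le C\delta_*$ for all $s\ge s_0$.
Since $v$ and $\nabla v$ are bounded, $E(s)\to0$ as $s\to\infty$.
Thus $\int_{s_0}^\infty\langle w_s^2\rangle\,ds\le C\delta_*$, and the case $z_0=0$ gives (ii).

Let $s_1\ge s_0$ and $\eta(s):=(1-(s-s_1)/L)^{1+a}$ on $[s_1,s_1+L]$.
Then $|\eta'|\le CL^{-1}\eta^{2/(p+1)}$, so that
\[
w^2|\eta'|\le\frac{p-1}{p+1}|w|^{p+1}\eta+CL^{-1-a}.
\]
Multiply the second inequality in \eqref{GK} by $\eta$ and integrate by parts.
The boundary term $-\frac12\langle w^2\rangle(s_1)$ is nonpositive, and we get
\begin{equation}\label{Lp1}
\int_{s_1}^{s_1+2}\langle|w|^{p+1}\rangle\,ds\le C(L\delta_*+L^{-a}).
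\end{equation}
The choice $s_1=-\log(4r^2)$ gives (i).

For (iii), write $|z|:=\max\{|x|,|t|^{1/2}\}$, and let $z_0$ maximize $(1-|z|)^a|v(z)|$ on $\overline{P_1^-}$.
It suffices to show that the maximum is at most $2^a$. Otherwise $r:=|v(z_0)|^{-1/a}\le(1-|z_0|)/2$.
Then $|v_{z_0,r}|\le2^a$ in $P_1^-$ and $|v_{z_0,r}(0)|=1$.
Interior estimates give $c=c(N,p)\in(0,1/2)$ such that $|v_{z_0,r}|\ge1/2$ in $P^-_{2c}$.
So the left-hand side of (i), with radius $cr$, is bounded below by a positive constant depending only on $N$ and $p$.
This is impossible if we choose first $L$ large and then $\epsilon_0$ small. $\Box$
\medskip

Applying Lemma~\ref{L21}~(i) with the vertex $(x,t+2r^2)$, we see that a classical solution near $\overline{P_8}$
with $\iint_{P_8}|v|^{p+1}\le M$ satisfies
\begin{equation}\label{Mor}
\iint_{P(z,r)}|v|^{p+1}\le C(N,p,M)\,r^\gamma\qquad\mbox{for $z\in P_2$ and $0<r\le1$}.
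\end{equation}
The assumption that $\beta$ is not an integer enters through the next lemma.

\begin{lemma}\label{L22}
Let $v_i$ be classical solutions in $P_{R_i}$, where $R_i\to\infty$,
and let $\{v_i\}$ be bounded in $L^{p+1}_\loc(\R^{N+1})$.
Then a subsequence converges to a distributional solution $v$ of \eqref{E},
strongly in $L^{p+1}_\loc$ and weakly in $H^1_\loc$, and $\nabla v_i\to\nabla v$ strongly in $L^2_\loc$.
\end{lemma}
{\bf Proof.}
Along a subsequence, $v_i$ converges weakly in $H^1_\loc$ and almost everywhere to a distributional solution $v$, and
\[
|v_i|^{p+1}dx\,dt\rightharpoonup\bar\lambda=|v|^{p+1}dx\,dt+\lambda,\qquad
|\partial_tv_i|^2dx\,dt\rightharpoonup\nu
\]
for nonnegative Radon measures $\lambda$ and $\nu$. It suffices to prove that $\lambda=0$.
Indeed, this gives the strong convergence in $L^{p+1}_\loc$. The convergence of the gradients then follows from
the first identity in \eqref{ids}, which also holds for $v$.

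By \eqref{Mor}, $\bar\lambda(P(z,r))\le Cr^\gamma$ for $r\le1$, locally uniformly in $z$. Moreover,
\begin{equation}\label{low}
\bar\lambda(P(z,5r))\ge\epsilon_0r^\gamma\qquad\mbox{for $z\in\supp\lambda$ and $r>0$}.
\end{equation}
Otherwise Lemma~\ref{L21}~(iii), applied in $P^-((x,t+r^2/8),4r)$, would bound $v_i$ uniformly near $z$.

Suppose that $\lambda\ne0$. By the upper bound, $\lambda$ vanishes on ${\mathcal H}^\gamma$-null sets.
Since $\gamma<N+2$, the standard density theorems show that ${\mathcal H}^\gamma$-almost every $z$ satisfies
\[
\lim_{r\to0}r^{-\gamma}\iint_{P(z,r)}|v|^{p+1}=0,\qquad\limsup_{r\to0}r^{-\gamma}\nu(P(z,r))<\infty .
\]
Choose such a point in $\supp\lambda$ and rescale about it.
The measure $\nu$ scales with the factor $r^{2-\gamma}$, so its rescalings tend to zero.
A diagonal argument produces classical solutions $\tilde v_l$, on domains exhausting $\R^{N+1}$, with
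\[
\tilde v_l\to0\quad\mbox{and}\quad\partial_t\tilde v_l\to0\quad\mbox{in $L^2_\loc$},\qquad
|\tilde v_l|^{p+1}dx\,dt\rightharpoonup\tilde\lambda\ne0 .
\]
The two bounds above show that $cr^\gamma\le\tilde\lambda(P(z,r))\le Cr^\gamma$ for all $z\in\supp\tilde\lambda$ and $r>0$.

By the first identity in \eqref{ids}, $|\nabla\tilde v_l|^2\rightharpoonup\tilde\lambda$,
so the energy densities converge to $\tilde\lambda/\beta$. By the second, $\tilde\lambda=\lambda_0\otimes dt$
for a measure $\lambda_0$ on $\R^N$. Let $\psi\ge0$ be smooth, nonincreasing, compactly supported in $[0,\infty)$,
and constant near $0$. Put $\varrho:=|x-x_0|/r$ and $X:=(x-x_0)\psi(\varrho)$. Then
\[
\dv X=N\psi+\varrho\psi',\qquad\nabla\tilde v_l\cdot DX\,\nabla\tilde v_l\le\psi|\nabla\tilde v_l|^2 .
\]
Testing the third identity in \eqref{ids} with $X$ times a nonnegative cutoff in time, we find
\[
\int\big((N-\beta)\psi(\varrho)+\varrho\psi'(\varrho)\big)\,d\lambda_0\le0 .
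\]
This says that $r^{\beta-N}\int\psi(|x-x_0|/r)\,d\lambda_0$ is nondecreasing in $r$.
Hence so is $r^{\beta-N}\lambda_0(B(x_0,r))$, and its limit as $r\to0$ is positive and finite
at every $x_0\in\supp\lambda_0$.
By Marstrand's theorem \cite[Theorem~14.10]{Ma}, a Radon measure can have a positive finite $s$-dimensional density
on a set of positive measure only if $s$ is an integer. This contradicts \eqref{A}. $\Box$

\begin{lemma}\label{L23}
Let $u\in L^{p+1}(P_8)$ be the a.e.\ limit of classical solutions $u_n$ near $\overline{P_8}$, with $|u_n|\le|u|$.
\begin{itemize}
\item[{\rm (i)}] For every $z_0\in P_1$,
$\displaystyle\iint_{P_1^-}|\Lambda_0u_{z_0,1}|^2|t|^{a-\frac N2-1}e^{-|x|^2/(4|t|)}\,dx\,dt<\infty$.
\item[{\rm (ii)}] If $z_i\in P_1$ and $r_i\to0$, then a subsequence of $u_{z_i,r_i}$ converges in $L^{p+1}_\loc(\R^{N+1})$
to a function $U$. It is a limit of rescalings of the $u_n$ as in Lemma~{\rm\ref{L22}},
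and $\iint_{P_R}|U|^{p+1}\le CR^\gamma$ for all $R>0$.
\item[{\rm (iii)}] If $z$ is a limit of points of $S(u_{z_i,r_i})$, then $U\not\equiv0$ in $P^-(z,r)$ for every $r>0$.
\end{itemize}
\end{lemma}
{\bf Proof.}
We have $u_n\to u$ in $L^{p+1}(P_8)$ and weakly in $H^1_\loc$.
So (i) follows from Lemma~\ref{L21}~(ii) by lower semicontinuity.
For (ii), choose $n_i$ so large that $(u-u_{n_i})_{z_i,r_i}\to0$ in $L^{p+1}_\loc$,
and use \eqref{Mor} and Lemma~\ref{L22}.

For (iii), suppose that $U=0$ in $P^-(z,r)$. For small $\theta>0$, the rescaled $L^{p+1}$ integral of $U$ over
$P^-((x,t+\theta),r)$, as in Lemma~\ref{L21}~(iii), is less than $\epsilon_0$.
For large $i$ the same holds for $u_{z_i,r_i}$, and hence for $(u_n)_{z_i,r_i}$ for all $n$.
Thus $u_{z_i,r_i}$ is bounded in $P^-((x,t+\theta),r/8)$.
For small $\theta$ this is a neighborhood of $z$, a contradiction. $\Box$

\begin{lemma}\label{L24}
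Let $k>\beta$. Let $W\in H^1_\loc(\R^k)\cap L^{p+1}_\loc(\R^k)$ be a nonnegative, nonzero solution to $-\Delta W=W^p$,
homogeneous of degree $-a$. If
\begin{equation}\label{stab}
\int pW^{p-1}\psi^2\,dx\le\int|\nabla\psi|^2\,dx\qquad\mbox{for all $\psi\in C_0^\infty(\R^k)$},
\end{equation}
then $k\ge N_*$.
\end{lemma}
{\bf Proof.}
Write $W=|x|^{-a}\Psi(x/|x|)$ and $b:=k-\beta$. Let $\eta:=|x|^{-b/2}\zeta(\log|x|)$, where $0\not\equiv\zeta\in C_0^\infty(\R)$.
Testing the equation with $W\eta^2$ gives, with integrals over the unit sphere,
\[
\int\Psi^{p+1}=\int|\nabla\Psi|^2+a(a+b)\int\Psi^2 .
\]
By density we may take $\psi=W\eta$ in \eqref{stab}. Combined with the equation, this gives
$(p-1)\int W^{p+1}\eta^2\le\int W^2|\nabla\eta|^2$, that is,
\[
(p-1)\int\Psi^{p+1}\int_\R\zeta^2\le\int\Psi^2\int_\R\Big(\zeta'^2+\frac{b^2}4\zeta^2\Big).
\]
The ratio $\int\zeta'^2/\int\zeta^2$ can be arbitrarily small, and $(p-1)a=2$.
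Hence $8(a+b)\le b^2$, which means $b\ge4+\sqrt{16+8a}$. $\Box$

\section{Proof of Theorem~\ref{T2}}
Let $u_n$ and $u$ be as in Theorem~\ref{T2}. The assertions are local and invariant under scaling.
We therefore assume that $\overline{P_8}\subset D$ and consider $S_0:=S(u)\cap P_{1/2}$.
Let $\sigma\in(0,1/4]$. For $z\in S_0$ and $0<r\le1$, we measure the gap between $u$ and $u_n$ by
\[
m_n(z,r):=\int_1^2\int_{B(0,1)}(u-u_n)_{z,r}\,dx\,dt .
\]
The following lemma bounds the decay of the gap, and relates its growth to the linearized operator.

\begin{lemma}\label{L31}
There is $C_0=C_0(N,p,\sigma)>1$ such that, for $z\in S_0$, $n\ge1$, and $0<r\le\sigma$,
\begin{equation}\label{har}
m_n(z,r)\le\iint_{P_2}(u-u_n)_{z,r}\le C_0\,m_n(z,r/\sigma).
\end{equation}
Let $m_n(z,\sigma^2r)>0$ and $\psi\in C_0^\infty(\R^N)$. If $\ell\in(0,1)$ and $\psi_\ell:=\psi(\cdot/\ell)$
is supported in $B(0,1)$, then $v:=(u_n)_{z,r}$ satisfies
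\begin{equation}\label{form}
\int_{\sigma^2/4}^{\sigma^2/2}\int\big(pv^{p-1}\psi_\ell^2-|\nabla\psi_\ell|^2\big)\,dx\,dt
\le C\ell^N\left(\log\frac1\ell+\frac{m_n(z,r/\sigma)}{m_n(z,\sigma^2r)}\right),
\end{equation}
where $C=C(N,p,\sigma,\psi)$.
\end{lemma}
{\bf Proof.}
By monotone convergence we may replace $u$ by $u_{n'}$, with $n'$ large, also in the definition of $m_n$.
Then $w:=(u_{n'}-u_n)_{z,r}$ is smooth and nonnegative, and by convexity
\begin{equation}\label{sup}
\partial_tw-\Delta w\ge pv^{p-1}w\ge0 .
\end{equation}
Comparison with the Dirichlet heat flow in $B(0,2/\sigma)$ gives $c=c(N,\sigma)>0$ such that
\begin{equation}\label{ker}
w(x,t')\ge c\int_{B(0,1/\sigma)}w(y,t)\,dy
\end{equation}
whenever $|x|<1/\sigma$, $-4\le t<t'\le2\sigma^{-2}$, and $t'-t\ge\sigma^2/8$.
Integrating over $|x|<1/\sigma$ and $t'\in(\sigma^{-2},2\sigma^{-2})$, we obtain
\begin{equation}\label{up}
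\int_{B(0,2)}w(y,t)\,dy\le Cm_n(z,r/\sigma)\qquad\mbox{for $|t|\le4$}.
\end{equation}
This proves \eqref{har}. Since $\sigma^2/4-2\sigma^4\ge\sigma^2/8$, we may also average \eqref{ker}
over $t\in(\sigma^4,2\sigma^4)$ to get
\[
w\ge w_0:=c\,m_n(z,\sigma^2r)>0\qquad\mbox{in $B(0,1)\times[\sigma^2/4,\sigma^2/2]$}.
\]
On this time interval, \eqref{sup} gives
\begin{align*}
\frac d{dt}\int\psi_\ell^2\log\frac w{w_0}\,dx
&\ge\int\left(pv^{p-1}\psi_\ell^2+\psi_\ell^2\frac{|\nabla w|^2}{w^2}
-2\psi_\ell\nabla\psi_\ell\cdot\frac{\nabla w}w\right)dx\\
&\ge\int\big(pv^{p-1}\psi_\ell^2-|\nabla\psi_\ell|^2\big)\,dx .
\end{align*}
At $t=\sigma^2/4$ the logarithm is nonnegative. At $t=\sigma^2/2$ we use
$\log(w/w_0)\le N\log(1/\ell)+\ell^Nw/w_0$ and \eqref{up}. This proves \eqref{form}. $\Box$
\medskip

Let $\epsilon\in(0,1)$ and $K\ge1$. We call an integer $j\ge0$ {\it $(\epsilon,K)$-good} for $z\in S_0$
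if $r:=\sigma^j\le\min\{\sigma,\epsilon\}$ and
\begin{itemize}
\item[(G1)] $\displaystyle\int_{-1/\epsilon}^{-\epsilon}\int_{B(0,1/\epsilon)}|\Lambda_0u_{z,r}|^2\,dx\,dt\le\epsilon$;
\item[(G2)] for some $n$, $\ 0<m_n(z,r/\sigma)\le\min\{\epsilon,\,Km_n(z,\sigma^2r)\}$.
\end{itemize}
We first show that most indices are good. It is essential that $K$ does not depend on $\epsilon$.

\begin{proposition}\label{P31}
For every $\vartheta\in(0,1)$ there is $K=K(N,p,\sigma,\vartheta)$ with the following property.
For every $\epsilon\in(0,1)$ and $z\in S_0$, there are arbitrarily large integers $J$ such that
at most $\vartheta J$ of the indices $0,\dots,J-1$ fail to be $(\epsilon,K)$-good for $z$.
\end{proposition}
{\bf Proof.}
By Lemma~\ref{L23}~(i), the integrals in (G1) are summable in $j$. So (G1) fails for only finitely many $j$.

Put $\mu_n(j):=m_n(z,\sigma^j)$. Lemma~\ref{L23}~(ii), (iii) imply that $\liminf_{r\to0}\iint_{P_2}u_{z,r}>0$.
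On the other hand, $u_n$ is bounded near $z$, so $(u_n)_{z,r}\to0$ uniformly in $P_2$ as $r\to0$.
By \eqref{har} there is therefore $\epsilon'\in(0,\epsilon]$, independent of $n$, such that
\[
\liminf_{j\to\infty}\mu_n(j)>\epsilon'\qquad\mbox{for every $n$}.
\]
Since $\mu_n(j+1)\le C_0\mu_n(j)$, all the numbers $\mu_n(j)$ are positive.
Let $J=J(n)$ be the first index with $\mu_n(J)\ge\epsilon'$.
For each fixed $j$ we have $\mu_n(j)\to0$ as $n\to\infty$. Hence $J(n)\to\infty$.

Take $n$ large and set $q_j:=C_0\mu_n(j)/\mu_n(j+1)$. Then
\[
q_j\ge1,\qquad\prod_{j=0}^{J-1}q_j=C_0^J\,\frac{\mu_n(0)}{\mu_n(J)}\le C_0^J .
\]
Thus at most $\vartheta J/6$ of these numbers exceed $C_0^{6/\vartheta}$.
If $1\le j\le J-2$ and none of $q_{j-1},q_j,q_{j+1}$ exceeds this value, then
\[
\mu_n(j-1)<\epsilon',\qquad\mu_n(j-1)\le K\mu_n(j+2),\qquad K:=C_0^{18/\vartheta}.
\]
This is (G2). So (G2) fails for at most $\vartheta J/2+2$ indices $j<J$, and the proposition follows. $\Box$
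\medskip

Next we show that, at a good scale, the singular set looks at most $d$-dimensional.

\begin{proposition}\label{P32}
There is $C_1=C_1(N)$ with the following property. For every $\sigma\in(0,1/4]$ and $K\ge1$,
there is $\epsilon\in(0,1)$ such that, if $F\subset S_0$ has diameter at most $\sigma^j$
and $j$ is $(\epsilon,K)$-good for every point of $F$, then
\begin{itemize}
\item[{\rm (i)}] $F$ is covered by at most $C_1\sigma^{-d}$ sets of diameter at most $\sigma^{j+1}$;
\item[{\rm (ii)}] if $p<p_{JL}$, the time coordinates of any two points of $F$ differ by at most $\sigma^{2j+2}$.
\end{itemize}
\end{proposition}
{\bf Proof.}
Suppose that there are $\epsilon_i\to0$ and sets $F_i$, with scales $r_i=\sigma^{j_i}\le\epsilon_i$,
for which the conclusion fails. Choose $z_i\in F_i$ and rescale about $z_i$ by the factor $r_i$.
Along a subsequence, $u_{z_i,r_i}\to U$ as in Lemma~\ref{L23}, and the rescaled sets $F_i$ converge
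in the Hausdorff distance to a compact set $F_\infty\ni0$ of diameter at most one.
Changing the points $z_i$ within $F_i$ only translates the limit. So we may assume that $F_\infty\subset\{t\ge0\}$.
Let $z_+=(x_+,t_+)$ be a point of $F_\infty$ with the largest time coordinate.
By (G1) and Lemma~\ref{L23}~(iii),
\begin{equation}\label{ss}
\Lambda_{z_0}U=0\ \mbox{ in $\{t<t_0\}$ for all $z_0\in F_\infty$},\qquad U\not\equiv0\ \mbox{ in $\{t<0\}$}.
\end{equation}

{\it Step 1: symmetries of $U$.}
For $z_0\in F_\infty$, the operator $X:=\Lambda_0-\Lambda_{z_0}=x_0\cdot\nabla+2t_0\partial_t$ annihilates $U$ in $\{t<0\}$.
So does the commutator $[X,\Lambda_0]=x_0\cdot\nabla+4t_0\partial_t$. Hence
\[
x_0\cdot\nabla U=0\quad\mbox{and}\quad t_0\,\partial_tU=0\qquad\mbox{in $\{t<0\}$}.
\]
Let $V\subset\R^N$ be the span of the space coordinates of the points of $F_\infty$, and put $k:=N-\dim V$.
In $\{t<0\}$, $U$ is invariant under translations along $V$.

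If $t_+>0$, then $U(x,t)=W(x)$ for $t<0$, where $W$ is homogeneous of degree $-a$ and invariant along $V$.
Since $x_+\in V$, we have $\Lambda_{z_+}(U-W)=0$ in $\{t<t_+\}$, while $U-W=0$ in $\{t<0\}$.
Dilating about $z_+$, we conclude that
\begin{equation}\label{static}
U(x,t)=W(x)\qquad\mbox{for $t<t_+$}.
\end{equation}

{\it Step 2: $\dim V\le d$.}
Let $Z_\varrho$ be the product of the unit ball of $V$ and the ball of radius $\varrho$ in $V^\perp$.
By Step~1 and self-similarity,
\[
\int_{-\varrho^2}^0\int_{Z_\varrho}|\partial_tU|^2\,dx\,dt
=\varrho^{k-\beta}\int_{-1}^0\int_{Z_1}|\partial_tU|^2\,dx\,dt\qquad\mbox{for all $\varrho>0$}.
\]
Suppose that $k<\beta$. Since $\partial_tU\in L^2_\loc(\R^{N+1})$, letting $\varrho\to0$ shows that both sides vanish.
So $U=W(x)$ in $\{t<0\}$ for a homogeneous function $W\in L^{p+1}_\loc$.
In the same way, $\int_{Z_\varrho}W^{p+1}=\varrho^{k-\beta}\int_{Z_1}W^{p+1}$ forces $W=0$, which contradicts \eqref{ss}.
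Therefore $k>\beta$, that is, $\dim V\le d$.

{\it Step 3: if $t_+\ge\sigma^2/2$, then $k\ge N_*$.}
Let $n_i$ be given by (G2) at $z_i$, and put $v_i:=(u_{n_i})_{z_i,r_i}$. By \eqref{har} and (G2),
\[
\iint_{P_2}(u_{z_i,r_i}-v_i)\le C_0\epsilon_i\to0 .
\]
Thus, along a subsequence, $v_i\to U$ almost everywhere in $P_2$.
Let $\psi\in C_0^\infty(\R^N)$ and let $\ell$ be small.
By \eqref{form}, (G2), \eqref{static}, and Fatou's lemma,
\[
\frac{\sigma^2}4\int\big(pW^{p-1}\psi_\ell^2-|\nabla\psi_\ell|^2\big)\,dx\le C\ell^N\Big(\log\frac1\ell+K\Big).
\]
Since $W^{p-1}$ is homogeneous of degree $-2$, the integral equals $\ell^{N-2}\int(pW^{p-1}\psi^2-|\nabla\psi|^2)\,dx$.
Dividing by $\ell^{N-2}$ and letting $\ell\to0$, we obtain \eqref{stab} on $\R^N$.
Using test functions with ever wider cutoffs along $V$, we obtain \eqref{stab} on $V^\perp\cong\R^k$.
Lemma~\ref{L24} now gives $k\ge N_*$.

{\it Step 4: conclusion.}
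We have $F_\infty\subset V\times[0,t_+]$. Either $t_+<\sigma^2/2$ and $\dim V\le d$, or
\[
t_+\le1\quad\mbox{and}\quad\dim V\le N-N_*<N-\beta-8 .
\]
In the second case $\dim V+2\le d$. In both cases $F_\infty$ is covered by at most $C_1(N)\sigma^{-d}$
open cylinders $P(z,\sigma/2)$, and these also cover the rescaled $F_i$ for large $i$.
If $p<p_{JL}$, then $N<N_*$ and only the first case can occur.
Then the time coordinates of the rescaled $F_i$ differ by less than $\sigma^2$ for large $i$.
This contradicts the choice of $F_i$. $\Box$
\medskip

\noindent{\bf Proof of Theorem~\ref{T2}.}
Enlarge $C_1$ so that every set of diameter at most $r$ is covered by at most $C_1\sigma^{-N-2}$ sets
of diameter at most $\sigma r$. Let $\vartheta\in(0,1)$ and $s:=d+2(N+2)\vartheta$.
Choose $\sigma\in(0,1/4]$ with $2C_1\sigma^{(N+2)\vartheta}\le1/2$.
Then take $K$ from Proposition~\ref{P31}, and $\epsilon$ from Proposition~\ref{P32}.

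For $I\subset\{0,\dots,J-1\}$, let $S(J,I)$ be the set of $z\in S_0$ such that $I$ is exactly the set of indices $j<J$
that are not good for $z$. It has diameter at most one.
A subset of $S(J,I)$ of diameter at most $\sigma^j$, where $j<J$, splits into pieces of diameter at most $\sigma^{j+1}$.
We need at most $C_1\sigma^{-d}$ pieces if $j\notin I$, by Proposition~\ref{P32}, and at most $C_1\sigma^{-N-2}$ otherwise.
There are at most $2^J$ choices of $I$. Hence $S_J:=\bigcup_{|I|\le\vartheta J}S(J,I)$ is covered by at most
\[
(2C_1)^J\sigma^{-(d+(N+2)\vartheta)J}\le2^{-J}\sigma^{-sJ}
\]
sets of diameter at most $\sigma^J$. By Proposition~\ref{P31}, $S_0\subset\bigcup_{J\ge J_0}S_J$ for every $J_0$.
Letting $J_0\to\infty$ gives ${\mathcal H}^s(S_0)=0$. Since $\vartheta$ is arbitrary, $\dim_PS_0\le d$.

Now let $p<p_{JL}$, and intersect $S_0$ with the graph of a $1/2$-H\"older continuous curve.
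By Proposition~\ref{P32}~(ii), at a good index the number of pieces needed is bounded in terms of
$N$ and the H\"older constant only. So the same argument applies with $d$ replaced by $0$. $\Box$

\section{Proof of Theorem~\ref{T1}}
We first show that a minimal solution with an arbitrary trace is an increasing limit of classical solutions.
The change of unknown below goes back to \cite{BCMR,BrC}.

\begin{lemma}\label{L41}
Let $\kappa>1$, and suppose that problem~\eqref{P} with the data $\kappa\mu$ has a solution in $Q_T$. Then
\[
u_\mu\le C_\kappa h_\mu\quad\mbox{in $Q_T$},\qquad C_\kappa:=(1-\kappa^{1-p})^{-1/(p-1)} .
\]
In particular, $u_\mu$ is classical, and it is bounded in $\Omega\times(\tau,T)$ for every $\tau\in(0,T)$.
\end{lemma}
{\bf Proof.}
We may assume that $\mu\ne0$. Fix $\tau\in(0,T)$, and set
$h(t):=h_\mu(t+\tau)$ and $U(t):=u_{\kappa\mu}(t+\tau)$. Then
\begin{equation}\label{Usup}
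U(t)\ge\kappa h(t)+\int_0^tG(t-s)U(s)^p\,ds .
\end{equation}
By (F1), $h(0)$ is bounded. Let $v=v^\tau$ be the classical solution of the Dirichlet problem with $v(0)=h(0)$.
Consider any interval $[0,t_1]\subset[0,T-\tau)$ on which $v$ is bounded. There $h\le v\le e^{Ct}h$.

For $1\le q<C_\kappa$, let $\Theta(q):=(q^{1-p}-1+\kappa^{1-p})^{-1/(p-1)}$.
Then $\Theta(1)=\kappa$, $\Theta'=(\Theta/q)^p$, and $\Theta/q$ is increasing, so $\Theta$ is convex.
For $b\in(1,C_\kappa)$, let $\Theta_b$ agree with $\Theta$ on $[1,b]$ and with its tangent line at $b$ on $[b,\infty)$.
It is convex, of class $C^{1,1}$, and satisfies $\Theta_b'\le(\Theta_b/q)^p$.
With $q:=v/h$, the function $Y:=h\,\Theta_b(q)$ is bounded, vanishes on $\partial\Omega$, and satisfies
\[
\partial_tY-\Delta Y=\Theta_b'(q)v^p-h\,\Theta_b''(q)|\nabla q|^2\le Y^p,\qquad Y(0)=\kappa h(0).
\]
By Duhamel's formula and \eqref{Usup},
\[
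\|(Y-U)_+(t)\|_\infty\le C\int_0^t\|(Y-U)_+(s)\|_\infty\,ds ,
\]
so that $Y\le U$. As $b\uparrow C_\kappa$, we have $Y\to\infty$ on the open set $\{v>C_\kappa h\}$.
Since $U$ is finite almost everywhere, this set is empty.
Consequently $v^\tau$ exists on $[0,T-\tau)$ and satisfies $v^\tau\le C_\kappa h_\mu(\cdot+\tau)$.

Let $\tau_i\downarrow0$. By Fatou's lemma, $\liminf_iv^{\tau_i}$ is a supersolution to problem~\eqref{P},
and it is bounded by $C_\kappa h_\mu$. This proves the estimate. The last assertion follows from (F1). $\Box$
\medskip

\noindent{\bf Proof of Theorem~\ref{T1}.}
Put $u_n:=u_{(1-1/n)\mu}$. By Lemma~\ref{L41} these are classical solutions in $Q_T$.
They increase to a solution with the data $\mu$ which lies below $u$, and hence equals $u$.
In the case of the half space, we extend $u_n$ and $u$ to odd functions of $x_N$.
Then each $u_n$ is a classical solution of \eqref{E} in $\R^N\times(0,T)$, and $|u_n|\le|u|$.

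{\it Step 1: {\rm (a)} implies {\rm (b)}.}
By (a) and Lemma~\ref{L41}, $u\le C_\kappa h_\mu$ in $Q_{T_0}$ for some $T_0\in(0,T)$.
So, for each $\tau\in(0,T_0)$, the functions $u_n(\tau)$ and $\nabla u_n(\tau)$ are bounded uniformly in $n$.
Let $x_0\in\R^N$ and $t_0\in(\tau,T)$.
Each $u_n$ is bounded, together with its derivatives, in $\R^N\times[\tau,t_0]$.
Hence \eqref{GK} holds for $u_n$ with $\chi\equiv1$ and $R=0$, and $E$ is bounded above independently of $n$.
The proof of \eqref{Lp1} then bounds $\int_{s_1}^{s_1+2}\langle|w|^{p+1}\rangle\,ds$
independently of $n$, for all $s_1\ge-\log(t_0-\tau)$. Since $\tau$ and $t_0$ are arbitrary, (b) follows.

Theorem~\ref{T2}, with $D=Q_T$, now gives (i) and (ii) for $S(u)\cap Q_T$. It remains to exclude boundary points.

{\it Step 2: the boundary is regular.}
Suppose that $z_0\in S(u)$ and $x_0\in\partial\Omega$.
Apply Lemma~\ref{L23}, after a preliminary scaling, to the odd extensions with $z_i=z_0$.
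We obtain a limit $U$, odd in $x_N$, of the form
\[
U(x,t)=(-t)^{-a/2}w(x/\sqrt{-t})\quad\mbox{for $t<0$},\qquad w\not\equiv0 .
\]
Here $w\ge0$ in $\Omega$, $w=0$ on $\partial\Omega$, and the integrals of $|\nabla w|^2+|w|^{p+1}$ over balls
grow at most polynomially in the radius.

Let $v$ be a classical solution that is odd in $x_N$, and let $\varphi\ge0$ be a test function.
On $\partial\Omega$ we have $e=\frac12(\partial_Nv)^2$. So the last component of the third identity in \eqref{ids} gives
\[
\int\!\!\int_\Omega\big(\partial_Nv\,\nabla v\cdot\nabla\varphi-e\,\partial_N\varphi+v_t\,\partial_Nv\,\varphi\big)\,dx\,dt
=-\frac12\int\!\!\int_{\partial\Omega}(\partial_Nv)^2\varphi\,dx'\,dt\le0 .
\]
By the convergence in Lemma~\ref{L22}, this inequality also holds for $U$.
The growth bound allows us to take $\varphi=\eta(t)\rho(x/\sqrt{-t})$,
with $0\le\eta\in C_0^\infty(-\infty,0)$ and $\rho(y)=e^{-|y|^2/4}$.
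We use $\partial_tU(\cdot,-1)=\frac a2w+\frac12y\cdot\nabla w$ and
$\int_\Omega w\,\partial_Nw\,\rho\,dy=\frac14\int_\Omega y_Nw^2\rho\,dy$. The result is
\[
\int_\Omega y_N\left(\frac12|\nabla w|^2+\frac a4w^2-\frac{w^{p+1}}{p+1}\right)\rho\,dy\le0 .
\]
On the other hand, testing $\dv(\rho\nabla w)=(\frac a2w-w^p)\rho$ with $y_Nw$ gives
\[
\int_\Omega y_Nw^{p+1}\rho\,dy=\int_\Omega y_N\left(|\nabla w|^2+\frac{2a+1}4w^2\right)\rho\,dy .
\]
Since $a(p+1)=2a+2$, these two relations combine to
\[
\int_\Omega y_N\left(\frac1\beta|\nabla w|^2+\frac{w^2}{4(p+1)}\right)\rho\,dy\le0 .
\]
Thus $w\equiv0$, a contradiction. $\Box$
\medskip

\noindent{\bf Proof of Corollary~\ref{C1}.}
A set of diameter $r$ projects into a time interval of length at most $r^2$.
So the set of singular times has dimension at most $d/2$.
We have $d=0$ if $\beta>N-1$, and $d\le1$ if $\beta>N-2$. These are the conditions in (i) and (ii). $\Box$

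\section{Optimality}
We prove Theorem~\ref{T3} by combining known solutions in fewer variables.
Let $k:=N-d$. Then $k>\beta$, that is, $k\ge3$ and $p>(k+2)/(k-2)$.
\medskip

\noindent{\bf Proof of Theorem~\ref{T3}~(i).}
Let $\phi\in C_0^\infty(\R^k)$ be nonnegative, nonzero, and radially nonincreasing.
Let $\kappa^*$ be the supremum of those $\kappa$ for which the classical solution in $\R^k$
with the data $\kappa\phi$ is global. It is known that $0<\kappa^*<\infty$, and that the classical solution
with the data $\kappa^*\phi$ blows up at a finite time $T^*$ (see \cite{Mi,So}).

Kaplan's argument bounds $\int v(x,t)e^{-|x|^2}dx$ by a constant for all global nonnegative classical solutions $v$.
So, as $\kappa\uparrow\kappa^*$, the global solutions increase to a function that is finite almost everywhere.
Hence the minimal solution $U$ with the data $\kappa^*\phi$ is global.
It is radially nonincreasing, so $(0,T^*)\in S(U)$.
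The function $u(x,t):=U(x_1,\dots,x_k,t)$ is a minimal solution on $\R^N$ with bounded data,
and $S(u)\supset\{0\}\times\R^d\times\{T^*\}$. Together with Theorem~\ref{T1}, this gives $\dim_PS(u)=d$. $\Box$
\medskip

For the remaining assertions we recall the radial steady states in $\R^n$, where $n>\beta$
(see \cite[Section~9]{QS} and \cite{Wa}). The singular steady state is
$U_*(x):=(a(n-2-a))^{1/(p-1)}|x|^{-a}$. The regular steady states $U_\alpha$, with $U_\alpha(0)=\alpha$,
satisfy $U_\alpha\le CU_*$ and converge to $U_*$ pointwise as $\alpha\to\infty$.
If $n\ge N_*$, the convergence is increasing. By dominated convergence, $U_\alpha\to U_*$ in $L^{p+1}_\loc$,
and $U_*$ satisfies \eqref{mild} with itself as the data.
\medskip

\noindent{\bf Proof of Theorem~\ref{T3}~(ii) and (iii).}
For (ii), take $n=k$ and $u(x,t):=U_*(x_1,\dots,x_k)$.
Then $S(u)=\{0\}\times\R^d\times(0,\infty)$, which has parabolic dimension $d+2$.
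For (iii), take $n=N\ge N_*$. The minimal solution with the data $U_*$ lies above every $U_\alpha$ and below $U_*$.
It therefore equals $U_*$. $\Box$

\begin{thebibliography}{99}
\small
\bibitem{BC} P.~Baras and L.~Cohen, Complete blow-up after $T_{\max}$ for the solution of a semilinear heat equation,
J. Funct. Anal. 71 (1987), 142--174.
\bibitem{BG} P.~Baras and J.~A.~Goldstein, The heat equation with a singular potential,
Trans. Amer. Math. Soc. 284 (1984), 121--139.
\bibitem{BP} P.~Baras and M.~Pierre, Crit\`ere d'existence de solutions positives pour des \'equations
semi-lin\'eaires non monotones, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 2 (1985), 185--212.
\bibitem{BS} S.~Blatt and M.~Struwe, An analytic framework for the supercritical Lane--Emden equation and its gradient flow,
Int. Math. Res. Not. (2015), 2342--2385.
\bibitem{BrC} H.~Brezis and X.~Cabr\'e, Some simple nonlinear PDE's without solutions,
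Boll. Unione Mat. Ital. Sez. B 1 (1998), 223--262.
\bibitem{BCMR} H.~Brezis, T.~Cazenave, Y.~Martel, and A.~Ramiandrisoa, Blow up for $u_t-\Delta u=g(u)$ revisited,
Adv. Differential Equations 1 (1996), 73--90.
\bibitem{CM} X.~Cabr\'e and Y.~Martel, Existence versus explosion instantan\'ee pour des \'equations de la chaleur
lin\'eaires avec potentiel singulier, C. R. Acad. Sci. Paris 329 (1999), 973--978.
\bibitem{CN} J.~Cheeger and A.~Naber, Quantitative stratification and the regularity of harmonic maps and minimal currents,
Comm. Pure Appl. Math. 66 (2013), 965--990.
\bibitem{CMS} O.~Chodosh, C.~Mantoulidis, and F.~Schulze, Generic regularity for minimizing hypersurfaces
in dimensions 9 and 10, arXiv:2302.02253.
\bibitem{CDZ} K.-S.~Chou, S.-Z.~Du, and G.-F.~Zheng, On partial regularity of the borderline solution of
semilinear parabolic problems, Calc. Var. Partial Differential Equations 30 (2007), 251--275.
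\bibitem{DP} G.~Y.~Diebou and N.~C.~Phuc, Optimal global well-posedness for semilinear heat equations, arXiv:2610.27365.
\bibitem{Fa} A.~Farina, On the classification of solutions of the Lane--Emden equation on unbounded domains of $\R^N$,
J. Math. Pures Appl. 87 (2007), 537--561.
\bibitem{FMP} M.~Fila, H.~Matano, and P.~Pol\'a\v cik, Immediate regularization after blow-up,
SIAM J. Math. Anal. 37 (2005), 752--776.
\bibitem{GV} V.~A.~Galaktionov and J.~L.~V\'azquez, Continuation of blowup solutions of nonlinear heat equations
in several space dimensions, Comm. Pure Appl. Math. 50 (1997), 1--67.
\bibitem{GK} Y.~Giga and R.~V.~Kohn, Characterizing blowup using similarity variables,
Indiana Univ. Math. J. 36 (1987), 1--40.
\bibitem{HS} R.~Hardt and L.~Simon, Area minimizing hypersurfaces with isolated singularities,
J. Reine Angew. Math. 362 (1985), 102--129.
\bibitem{HI18} K.~Hisa and K.~Ishige, Existence of solutions for a fractional semilinear parabolic equation
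with singular initial data, Nonlinear Anal. 175 (2018), 108--132.
\bibitem{HI24} K.~Hisa and K.~Ishige, Initial traces of solutions to a semilinear heat equation
under the Dirichlet boundary condition, arXiv:2412.06200.
\bibitem{HIT} K.~Hisa, K.~Ishige, and J.~Takahashi, Initial traces and solvability for a semilinear heat equation
on a half space of $\R^N$, arXiv:2209.06398.
\bibitem{Lin} F.-H.~Lin, Gradient estimates and blow-up analysis for stationary harmonic maps,
Ann. of Math. 149 (1999), 785--829.
\bibitem{MM} H.~Matano and F.~Merle, Classification of type I and type II behaviors for a supercritical
nonlinear heat equation, J. Funct. Anal. 256 (2009), 992--1064.
\bibitem{Ma} P.~Mattila, Geometry of Sets and Measures in Euclidean Spaces, Cambridge Univ. Press, 1995.
\bibitem{Mi} N.~Mizoguchi, On the behavior of solutions for a semilinear parabolic equation
with supercritical nonlinearity, Math. Z. 239 (2002), 215--229.
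\bibitem{Ng} Q.-H.~Nguyen, Potential estimates and quasilinear parabolic equations with measure data, arXiv:1405.2587.
\bibitem{NST} W.-M.~Ni, P.~E.~Sacks, and J.~Tavantzis, On the asymptotic behavior of solutions of certain
quasilinear parabolic equations, J. Differential Equations 54 (1984), 97--120.
\bibitem{QS} P.~Quittner and Ph.~Souplet, Superlinear Parabolic Problems, 2nd ed., Birkh\"auser, 2019.
\bibitem{So} Ph.~Souplet, Morrey spaces and classification of global solutions for a supercritical
semilinear heat equation in $\R^n$, J. Funct. Anal. 272 (2017), 2005--2037.
\bibitem{SW} Ph.~Souplet and F.~B.~Weissler, Regular self-similar solutions of the nonlinear heat equation
with initial data above the singular steady state, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 20 (2003), 213--235.
\bibitem{WW} K.~Wang and J.~Wei, Nonexistence of type II blowups for an energy critical nonlinear heat equation,
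arXiv:2101.07186.
\bibitem{Wa} X.~Wang, On the Cauchy problem for reaction-diffusion equations,
Trans. Amer. Math. Soc. 337 (1993), 549--590.
\end{thebibliography}
\end{document}
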